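# $p$-adic twisted triple product $L$-functions for Hida families of arbitrary level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a totally real étale cubic algebra over a totally real field $F$, and let $p$ be any prime. To a primitive nearly ordinary Hida family on $\mathrm{GL}_2$ over $E$, of any tame level and nebentypus, we attach a $p$-adic twisted triple product $L$-function in the weight and cyclotomic variables. It interpolates the primitive $L$-values at all balanced critical points, and its denominator is bounded by the congruence ideal. We also treat a single form of small positive slope.

## 1. Introduction

Hsieh and Yamana [HY, Theorem A] attached a four-variable $p$-adic $L$-function to three Hida families of elliptic modular forms. They assume that the tame levels are square-free and that the nebentypus characters are powers of the Teichmüller character. The purpose of this article is to remove both assumptions, and to replace $\mathbf Q\times\mathbf Q\times\mathbf Q$ by any totally real étale cubic algebra $E=E_1\times\dots\times E_r$ over a totally real field $F$. The prime $p$ may decompose in any way in $F$ and $E$. We first introduce the terms of the interpolation formula.

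### 1.1. Hida families over a cubic algebra

Fix an isomorphism $\mathbf C\simeq\overline{\mathbf Q}_p$ and put $\Sigma=\mathrm{Hom}(E,\mathbf R)$. Then $c^m$ is defined for $m\in\mathbf Z^\Sigma$ and $c$ in $E_\infty^\times$ or $E_p^\times$. The letters $v$ and $w$ denote places of $F$ and $E$, and $\mathrm{tr}$, $\mathrm N$ are the trace and norm of $E/F$. Let $\psi$ be the standard character of $\mathbf A_F/F$, equal to $e^{2\pi ix}$ at real places, and put $\psi_E=\psi\circ\mathrm{tr}$. Additive measures are self-dual, and $d^\times c=dc/|c|$. Let $\mathfrak d$ be the different of $E/\mathbf Q$. Let $\mathbf d$ be a finite idele which generates $\mathfrak d$ away from $p$ and is $1$ at $p$. Frobenius elements are geometric. We write $\rho$ for right translation and put
$$n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\quad n^-(u)=\begin{pmatrix}1&0\\u&1\end{pmatrix},\quad t(c)=\begin{pmatrix}c&0\\0&1\end{pmatrix},\quad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

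A *weight* is a pair $k,m\in\mathbf Z^\Sigma$ with all $k_\tau\ge2$ and with $2m-k$ constant on each factor $E_i$. A form $g$ on $\mathrm{GL}_2(\mathbf A_E)$ has this weight if it has $\mathrm{SO}(2)^\Sigma$-type $k$ and $E_\infty^\times$ acts by $z^{2m-k}$. Define $\mathbf a(c,g)$ from its $\psi_E$-Whittaker function by
$$W_g(t(cY))=\mathbf a(c,g)\,c_p^{-m}\,Y^me^{-2\pi\sum Y_\tau}\qquad(c\in\mathbf A_{E,f}^\times,\ Y\in E_\infty,\ Y\gg0).$$
This is a constant if $g$ is holomorphic, and a polynomial in $Y^{-1}$ if $g$ is nearly holomorphic.

Let $\Pi$ be a cuspidal representation generated by a holomorphic form of weight $(k,m)$. Let $\omega$ be its central character and $\mathfrak n$ its prime-to-$p$ conductor. It is essentially tempered [Bl]. Let $V_\Pi$ be the system of Galois representations of the fields $E_i$ attached to $\Pi|\cdot|^{1/2}$. These are compatible with the local Langlands correspondence away from $p$.

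A *refinement* of $\Pi$ is a character $\alpha$ of $E_p^\times$ such that $\alpha\mathbf 1_{\mathfrak d^{-1}}$ lies in the Kirillov model of $\Pi_p$. Put $\beta=\omega|\cdot|\alpha^{-1}$. We call $\Pi$ *nearly ordinary* if it has a refinement with $c^m\alpha(c)$ a $p$-adic unit for all $c$. Let $f_\Pi\in\Pi$ be the holomorphic form which is new away from $p$, has Kirillov function $\alpha\mathbf 1_{\mathfrak d^{-1}}$ at $p$, and satisfies $\mathbf a(\mathbf d^{-1},f_\Pi)=1$.

Let $\mathcal O\subset\overline{\mathbf Q}_p$ be the valuation ring of a finite extension of $\mathbf Q_p$. Let $\mathbf I\supset\mathcal O$ be a complete Noetherian normal local domain with finite residue field.

**Definition 1.1.** A *primitive Hida family* $\boldsymbol\Pi$ of tame conductor $\mathfrak n$ consists of a set $\mathfrak X$ of continuous $\mathcal O$-algebra maps $Q:\mathbf I\to\overline{\mathbf Q}_p$ and of nearly ordinary representations $\Pi_Q$ of prime-to-$p$ conductor $\mathfrak n$, subject to two conditions.

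1. There are continuous $\mathbf I^\times$-valued characters $\boldsymbol\omega$ of $\mathbf A_{E,f}^\times$ and $\boldsymbol\alpha$ of $E_p^\times$ which specialize at each $Q$ to $\omega(z)z_p^{2m-k}$ and $c^m\alpha(c)$.
2. Each $E_i$ has a two-dimensional Galois representation over $\mathrm{Frac}\,\mathbf I$ which acts continuously on a finitely generated $\mathbf I$-lattice. For each $Q$ it has a stable free lattice over the localization $\mathbf I_Q$, and the fibres give $V_{\Pi_Q}$.

Products of primitive components of the nearly ordinary Hecke algebras of the $E_i$ give such families [H1, H2]. So do their subfamilies, for example the ordinary ones.

### 1.2. Twisted triple product $L$-functions

Let $\Gamma$ be the Galois group of the cyclotomic $\mathbf Z_p$-extension of $F$. We view it as an open subgroup of $1+2p\mathbf Z_p$. Fix a finite order Hecke character $\varepsilon_0$ of $F$, of any conductor.

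Let $Q\in\mathfrak X$, let $j\in\mathbf Z$, and let $\chi$ be a finite order character of $\Gamma$. These define a point $\mathbf x=(Q,j,\chi)$ of $\mathbf I[[\Gamma]]$, with $\gamma\mapsto\gamma^j\chi(\gamma)$. Write $\mathrm{As}$ for tensor induction from $E$ to $F$ and $\mathrm{Teich}$ for the Teichmüller character, and put
$$\varepsilon=\varepsilon_0\chi\,\mathrm{Teich}^{-j}|\cdot|^j,\qquad V_{\mathbf x}=\mathrm{As}(V_{\Pi_Q})\otimes\varepsilon,\qquad L(V_{\mathbf x},s)=\prod_{v\nmid\infty}L\bigl(s+\tfrac32,\mathrm{As}\,\Pi_{Q,v}\otimes\varepsilon_v\bigr).$$
No Euler factor is omitted. For $E=F^3$ this is the usual triple product $L$-function.

For a real place $v$, put $j_v=j+\sum_{\tau|v}m_\tau$ and $k_v^*=\max_{\tau|v}k_\tau$. We call $\mathbf x$ *balanced* if
$$k_v^*\le j_v\le\sum_{\tau|v}k_\tau-k_v^*-2\qquad\text{for all }v\mid\infty.$$
We assume that the points $Q$ occurring in balanced points are Zariski dense in $\mathrm{Spec}\,\mathbf I$.

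At a balanced point $L(V_{\mathbf x},s)$ is entire. Indeed, by [Ch, Theorem 1.4] a pole requires a Dedekind zeta factor, and the archimedean parameters of $V_{\mathbf x}$ contain no character. With $\Gamma_{\mathbf C}(s)=2(2\pi)^{-s}\Gamma(s)$, put
$$\Gamma_{\mathbf x}=\prod_{v|\infty}\Gamma_v,\qquad \Gamma_v=\Gamma_{\mathbf C}(j_v)\prod_{\tau|v}\Gamma_{\mathbf C}(j_v+1-k_\tau).$$

### 1.3. The Euler factor at $p$ and the period

Define characters of $F_p^\times$ and $E_p^\times$ by
$$\delta_0=\varepsilon\cdot\alpha|_{F_p^\times},\qquad\delta_1=\beta\alpha^{-1}\cdot(\delta_0\circ\mathrm N).$$
Taking products over the places above $p$, put
$$\mathcal E_p(\mathbf x)=\bigl[\gamma(s,\delta_0,\psi)\,\gamma(s,\delta_1,\psi_E)\,L_p(V_{\mathbf x},s)\bigr]^{-1}\Big|_{s=0}.$$
The rank four Panchishkin subrepresentation has semisimplified parameter $\delta_0\oplus\mathrm{Ind}\,\delta_1$. So $\mathcal E_p$ is the factor of Coates and Perrin-Riou, up to a Langlands constant independent of $\mathbf x$.

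For finite $w\nmid p\mathfrak n$ put $D_w=L(1,\Pi_w,\mathrm{Ad})$. For $w\mid\mathfrak n$ put $D_w=(1-|\lambda_w|^2q_w^{-1})^{-1}$, where $(1-\lambda_wq_w^{-s})^{-1}$ is the standard $L$-factor of the unitary twist of $\Pi_w$. The period is the following modified Petersson norm:
$$\Omega(\Pi)=2^{r-2[F:\mathbf Q]}\cdot\frac{\gamma(0,\beta\alpha^{-1},\psi_E^{-1})}{\mathrm{vol}(\mathcal O_{E,p}^\times)}\cdot\prod_{\tau\in\Sigma}(-i)^{k_\tau+1}\frac{\Gamma_{\mathbf C}(k_\tau)}{\pi}\cdot L^{(p\mathfrak n\infty)}(1,\Pi,\mathrm{Ad})\prod_{w|\mathfrak n}D_w .$$
The numbers to be interpolated are
$$L^*(\mathbf x)=\frac{\Gamma_{\mathbf x}\,L(V_{\mathbf x},0)}{\Omega(\Pi_Q)}\cdot i^{\sum_\tau(k_\tau-1)}\cdot\mathcal E_p(\mathbf x).$$

### 1.4. The main results

Write $f_Q=f_{\Pi_Q}$. Consider the holomorphic cusp forms which have the weight and central character of $f_Q$, and which transform like $f_Q$ under $K_0(\mathfrak n)$ away from $p$, under $n(\mathcal O_{E,p})$ and under $t(\mathcal O_{E,p}^\times)$. For $c\in\mathcal O_{E,p}\cap E_p^\times$, let $U(c)$ be $c^m$ times the average of $\rho(n(u)t(c))$ over $u\in\mathcal O_{E,p}$. Thus
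$$\mathbf a(c',U(c)g)=\mathbf 1_{\mathfrak d^{-1}}(c'_p)\,\mathbf a(cc',g).$$
Let $S_Q$ be the subspace on which the eigenvalues of $U(p)$ are $p$-adic units. It is finite-dimensional, because $U(p)$ lowers the level. Its $\Pi_Q$-isotypic part is spanned by $f_Q$, because $c^m\beta(c)$ has the valuation of $c^{k-1}$. Let $\mathrm{pr}_Q(g)$ be the coefficient of $f_Q$ in $g\in S_Q$.

The *congruence ideal* $C(\boldsymbol\Pi)$ consists of those $H\in\mathbf I$ for which some polynomial over $\mathbf I$ in the Hecke operators acts on every $S_Q$ by $g\mapsto H(Q)\,\mathrm{pr}_Q(g)f_Q$.

**Theorem A.** *Let $F$, $E$, $p$, $\mathfrak n$ and $\varepsilon_0$ be arbitrary, and let $\boldsymbol\Pi$ be a primitive Hida family of tame conductor $\mathfrak n$. Suppose that $\mathcal O$ contains $\mu_M$, for a certain integer $M$ depending only on $E/F$, $\mathfrak n$ and $\varepsilon_0$. Then for every $H\in C(\boldsymbol\Pi)$ there is a unique $\mathcal L_H\in\mathbf I[[\Gamma]]$ such that*
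$$\mathcal L_H(\mathbf x)=H(Q)\cdot L^*(\mathbf x)$$
*at every balanced point $\mathbf x=(Q,j,\chi)$.*

By uniqueness, $\mathcal L=\mathcal L_H/H$ does not depend on $H\neq0$. For families coming from Hecke algebras, $C(\boldsymbol\Pi)$ contains the product of the usual congruence ideals, which by Hida's control theorem vanishes at no arithmetic point. Thus $\mathcal L(\mathbf x)=L^*(\mathbf x)$ at all balanced points, and $C(\boldsymbol\Pi)\cdot\mathcal L\subset\mathbf I[[\Gamma]]$.

For a single form, ordinarity can be relaxed.

**Theorem B.** *Let $\Pi$ have a refinement $\alpha$ with $\alpha_w\ne\beta_w$ for all $w\mid p$. Put $h=\mathrm{ord}_p(p^m\alpha(p))$, and suppose that the number of balanced integers $j$ exceeds $2h$. Then there is a unique distribution of order $2h$ on $\Gamma$ with value $L^*(\mathbf x)$ at every balanced point $\mathbf x=(j,\chi)$.*

**Remark 1.2.** In the setting of [HY], the Rankin–Selberg formula for the Petersson norm gives $\Omega(\Pi)=\Omega^\dagger_f\Omega^\dagger_g\Omega^\dagger_h/(4N_1N_2N_3)$, up to the choice of additive character in the Gauss sums. We need $\mathbf I$ to be a normal domain only for Lemma 3.2, which is immediate in that setting. So for odd $p$ we recover [HY, Theorem A].

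For $p=2$ our integrality statement carries this extra factor $4$. With our definition of $C(\boldsymbol\Pi)$, some power of $2$ is needed. Three copies of the newform of weight $2$ and level $14$ form a one-point family with $\dim S_Q=1$, and the formula of Gross and Kudla [GK] gives the central value $\pm1/42$ in the normalization of [HY].

The first cyclotomic $p$-adic triple product $L$-functions are due to Böcherer and Panchishkin [BP], for three elliptic newforms. Central values were interpolated in the weight variables in [GS] and [Hs], and for $E$ with a quadratic factor in [BF] and [KL], among others. Those triple product functions have no cyclotomic variable. A remark in [HY] announces work on general levels and on twisted triple products of finite slope; we know of no written account of it. We do not treat unbalanced critical points or families of positive slope.

### 1.5. Outline of the construction

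As in [HY], we interpolate the integral of Garrett and Piatetski-Shapiro–Rallis [PSR] by Hida's method. From [HY] we take the use of big cell sections at $p$, and the observation that the ordinary projector sees only Fourier indices with zero diagonal. The additional steps are these.

- We compute the $p$-adic integral for all cubic algebras at once, using equivariance under the Borel subgroup (§2).
- At a bad prime we use two sections (§3). One is integral over the whole family but loses the Euler factor. The other recovers the Euler factor, but only for a fixed $Q$ and with a denominator.
- One archimedean section serves for all balanced weights, in place of the four parity types of [HY] (§4).

In §5 we build the family of pull-backs. In §6 we compare the two sections by Weierstrass division and obtain Theorem A. Theorem B is proved in §7.

## 2. The local zeta integral at $p$

### 2.1. Sections and zeta integrals

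Over $\overline F$, the algebra $\mathrm{End}_F(E)$ becomes the algebra of $3\times3$ matrices. The subalgebra $E$ is the diagonal, and the adjoint for the trace form is transposition. Let $\mathcal S$ be the space of symmetric elements. For $y\in E$, let $[y]\in\mathcal S$ have zero diagonal and $(j,k)$-entry $y_i$, where $\{i,j,k\}=\{1,2,3\}$. This recipe commutes with permutations, so it is defined over $F$. For $B=B(x,y):=x+\frac12[y]$ we have
$$\mathrm{tr}\bigl(B\cdot(u+[z])\bigr)=\mathrm{tr}(xu+yz),\qquad4\det B=4\mathrm Nx+\mathrm Ny-\mathrm{tr}(xy^2).\tag{2.1}$$
We give $\mathcal S$ the measure $du\,dz$.

Write elements of $\mathrm{GSp}_6=\mathrm{GSp}(E^2,\mathrm{tr}\circ\det)$ as block matrices over $\mathrm{End}_F(E)$, with lower row $(C,D)$ and similitude $\nu$. Let $P$ be the parabolic subgroup $C=0$. The group $G=\{g\in\mathrm{GL}_2(E):\det g\in F^\times\}$ lies in $\mathrm{GSp}_6$.

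Put $Z_1=1+[1]$, choose $u_1\in E$ of trace $1$, and set $\eta=n^-(Z_1)n(-u_1)$. Its lower row satisfies
$$\det(CZ+D)=\mathrm{tr}(Z_1Z)\qquad(Z\in\mathcal S),\tag{2.2}$$
so the choice of $u_1$ plays no role. The element $\eta$ represents the open $G$-orbit on $P\backslash\mathrm{GSp}_6$ [PSR]. Its stabilizer is $F^\times R$, where $R=t(F^\times)U^0$ and $U^0=\{n(u):\mathrm{tr}\,u=0\}$.

Until §5 we work at one place $v$ and often drop it from the notation. Define characters of $F^\times$ by $\xi=\varepsilon\omega|\cdot|^2$ and $\theta=\varepsilon\xi$. Let $I(\omega,\varepsilon)$ be the space of smooth functions on $\mathrm{GSp}_6(F)$ which transform on the left under $P$ by
$$\theta(\nu^2/\det D)\,\varepsilon(\nu)^{-1}\,|\nu/\det D|^2.$$
A subscript $s$ means that $\varepsilon$ is replaced by $\varepsilon|\cdot|^s$.

We need forms on $\mathrm{GL}_2(E)$ rather than on $G$. By a *section* we therefore mean a smooth function $\varphi$ on $\mathrm{GSp}_6(F)\times\mathrm{GL}_2(E)$ such that
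$$\varphi(\cdot,g)\in I(\omega,\varepsilon),\qquad\varphi(\tilde g,zhg)=\omega(z)\varphi(\tilde gh,g)\quad(z\in E^\times,\ h\in G).$$
The group $\mathrm{GL}_2(E)$ acts by right translation in the second variable. By (2.2), $\varphi(\eta,ut(a)g)=\xi(a)\varphi(\eta,g)$ for $u\in U^0$ and $a\in F^\times$.

Let $v$ be finite. Let $K\supset\mathcal O_E^\times$ be a compact subgroup of $\mathrm{GL}_2(E)$, with a character $\sigma$ extending $\omega|_{\mathcal O_E^\times}$. If $f\in I(\omega,\varepsilon)$ transforms by $\sigma$ under $K\cap G$, its *extension* is the section supported on $E^\times GK$ with
$$\varphi(\tilde g,zhk)=\omega(z)\sigma(k)f(\tilde gh).$$
This is well defined because $z^2\in F^\times\mathcal O_E^\times$ implies $z\in F^\times\mathcal O_E^\times$, as one sees by taking norms. At a real place we use the same formula with $K=\{\pm1\}^3$.

Give $\mathrm{PGL}_2(E)$ the measure $|c|\,du\,d^\times c\,du'$ in the coordinates $n(u)Jt(c)n(u')$. The product of these measures is the Tamagawa measure. Give $U^0$ the measure compatible with $\mathrm{tr}:E\to F$. For Whittaker functions $W\in\mathcal W(\Pi,\psi_E)$ and $W'\in\mathcal W(\Pi^\vee,\psi_E^{-1})$, put
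$$\langle W,W'\rangle=\int_{E^\times}W(t(c))W'(t(c))\,d^\times c,\qquad Z(W',\varphi)=\int_{U^0\backslash\mathrm{PGL}_2(E)}W'(g)\varphi(\eta,g)\,dg.$$
The pairing is invariant. Since $E^\times G$ has finite index, $Z(W',\varphi_s)$ is a finite sum of the integrals of [PSR, I1]. It converges for $\mathrm{Re}\,s\gg0$ and continues meromorphically. For $B\in\mathcal S$, put
$$W_B(g)=W_B(g,\varphi)=\int_{\mathcal S}\varphi(Jn(Z),g)\,\psi(-\mathrm{tr}\,BZ)\,dZ.$$

### 2.2. Unramified places

Suppose that all data are unramified. Let $\varphi$ be the extension of the spherical vector, and let $W'$ be spherical with $W'(1)=1$. By [PSR, Theorem 3.1],
$$Z(W',\varphi_s)=\frac{L_v(V_{\mathbf x},s)}{\zeta_{E_v}(2)\Delta_v(s)},\qquad\Delta_v(s)=L(2s+2,\theta)L(4s+2,\theta^2).\tag{2.3}$$
For $\det B\ne0$, the theory of the Siegel series [Sh2, §13] shows that $\Delta_v(0)W_B(t(c))$ is a Laurent polynomial in $\varepsilon(\varpi_v)$ and the $\omega(\varpi_w)$, with coefficients in $\mathbf Z[1/q_v]$. For a global $B$ and an idele $c$, it equals $1$ at almost all $v$.

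### 2.3. The ordinary functional

Let $v\mid p$. The rest of §2 holds for any refinement $\alpha$. For an $\mathcal O_E$-lattice $L\subset E$, let $V_L\in\mathcal W(\Pi^\vee,\psi_E^{-1})$ have Kirillov function $\alpha\omega^{-1}\mathbf 1_L$. Put $W'_L=\rho(J^{-1})V_L$.

**Lemma 2.1.** *For each $W\in\mathcal W(\Pi,\psi_E)$, the number $\lambda(W)=\langle W,W'_L\rangle$ is independent of $L$ for large $L$. We have $\lambda(\rho(n(u)t(c))W)=\alpha(c)\lambda(W)$. If $W$ has Kirillov function $\alpha\mathbf 1_{\mathfrak d^{-1}}$, then $\lambda(W)=\gamma(0,\beta\alpha^{-1},\psi_E^{-1})$.*

*Proof.* If $L'\supset L$, the average of $V_{L'}$ over $n(L^\perp)$ is $V_L$, where $L^\perp$ is the dual lattice. This gives the first claim.

Next, $\rho(t(c))V_L=\alpha\omega^{-1}(c)V_{c^{-1}L}$. So any compact subgroup of $n^-(E)$ fixes $V_L$ for large $L$. For bounded $u$ and large $L$ we get
$$\rho(t(c)n(u))W'_L=\alpha(c)^{-1}W'_{cL},\tag{2.4}$$
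which gives the second claim.

In particular $W'_L(t(c))$ is supported in $\mathfrak d^{-1}$. The $\mathrm{GL}_2$ functional equation [JL, Theorem 2.18] gives
$$\int W'_L(t(c))\alpha(c)|c|^{-s}d^\times c=\gamma(s,\beta\alpha^{-1},\psi_E^{-1})\cdot\gamma(s,1,\psi_E^{-1})\int_L|c|^sd^\times c.$$
By Tate's functional equation, the product of the last two factors is $1$ at $s=0$. ∎

### 2.4. The section and its integral

Let $\sigma$ be the character $\mathrm{diag}(c,d)\mapsto\alpha(c/d)\omega(d)$. The diagonal torus of $G$ is generated by $F^\times$ and the elements $h_z=\mathrm{diag}(z,\mathrm Nz/z)$ with $z\in E^\times$.

A Schwartz function $\Phi$ on $\mathcal S$ defines a vector $f_\Phi\in I(\omega,\varepsilon)$, supported on $PJn(\mathcal S)$, by $f_\Phi(Jn(Z))=\Phi(Z)$. Right translation by $h_z$ acts by
$$(h_z\Phi)(u+[z'])=\xi(\mathrm Nz)\,\Phi\bigl(u\,\mathrm Nz/z^2+[zz']\bigr).\tag{2.5}$$
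From the definitions,
$$\xi(\mathrm Nz)\,|\mathrm Nz|^{-1}=\sigma(h_z)\,\delta_1(z).\tag{2.6}$$

Take $\Phi(u+[z])=\Phi_1(u)\Phi_0(z)$, where
$$\Phi_1(u)=\int_{p\mathcal O_E}\psi_E(xu)\,dx,\qquad\Phi_0(z)=\int_{\mathcal O_E^\times}\delta_1(y)\psi_E(yz)\,dy.$$
Let $K$ be the group of diagonal matrices with unit entries. By (2.5) and (2.6), $f_\Phi$ transforms by $\sigma$ under $K\cap G$. Let $\varphi$ be its extension. It is fixed by $n(\mathcal O_E)$, and
$$W_{B(x,y)}(t(c))=\alpha(c)\,\mathbf 1_{p\mathcal O_E}(x)\,\delta_1(y)\mathbf 1_{\mathcal O_E^\times}(y)\qquad(c\in\mathcal O_E^\times).\tag{2.7}$$
By (2.1), this vanishes for singular $B$.

**Proposition 2.2.** *For large $L$,*
$$Z(W'_L,\varphi_s)=\mathrm{vol}(\mathcal O_E^\times)\,\gamma(s,\delta_0,\psi)^{-1}\gamma(s,\delta_1,\psi_E)^{-1}.$$

*Proof.* Take $\mathrm{Re}\,s\gg0$ and absorb $s$ into $\varepsilon$. Allow $\Phi_1$ to be any multiple of the characteristic function of an $\mathcal O_E$-lattice. Allow $\Phi_0$ to be any Schwartz function transforming by $\delta_1^{-1}$ under $\mathcal O_E^\times$. We claim that for large $L$
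$$Z(W'_L,\varphi)=\gamma(0,\delta_0,\psi)^{-1}\int_E\Phi_1(u)\,du\int_{E^\times}\Phi_0(-z)\delta_1(z)\,d^\times z.\tag{2.8}$$
The proposition then follows from Tate's functional equation.

The linear form $Z(\cdot,\varphi)$ is smooth, so it equals $\langle W_\varphi,\cdot\rangle$ for an equivariant map $\varphi\mapsto W_\varphi$. The left side of (2.8) is $\lambda(W_\varphi)$. By Lemma 2.1 it depends on $\Phi_1$ only through $\int\Phi_1$, and $h_z$ multiplies it by $\sigma(h_z)$. By (2.5) and (2.6), replacing $\Phi_0$ by $\Phi_0(z\,\cdot)$ therefore multiplies both sides by $\delta_1(z)^{-1}$.

For each $w\mid v$ in turn, replace $\Phi_0$ by $\Phi_0-\Phi_0(\varpi_w\,\cdot)$. Both sides are multiplied by $1-\delta_1(\varpi_w)^{-1}\neq0$. So we may assume that $\Phi_0$ has compact support in $E^\times$.

Use the coordinates $t(a)n(u_1)Jb$ on $U^0\backslash\mathrm{PGL}_2(E)$, where $a\in F^\times$ and $b=t(c)n(u)$. The measure is $|a|^{-2}d^\times a\,|c|\,d^\times c\,du$. Since $\eta n(u_1)J=Jn(-Z_1)$,
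$$Z(W'_L,\varphi)=\iint\varphi(Jn(-Z_1),b)\left(\int_{F^\times}\psi(-a)W'_L(t(a)Jb)\,\varepsilon\omega(a)\,d^\times a\right)|c|\,d^\times c\,du.$$
The first factor is supported on $c\in F^\times E^{\times2}\mathcal O_E^\times$. The map $z\mapsto c=z^2/\mathrm Nz$ induces an isomorphism
$$E^\times/\mathcal O_E^\times\simeq F^\times E^{\times2}\mathcal O_E^\times/\mathcal O_E^\times,$$
and $t(c)=(z/\mathrm Nz)h_z$. By (2.5), $b$ ranges over a compact set. So for large $L$, (2.4) shows that the inner integral is
$$\alpha(c)^{-1}\int_{F^\times\cap cL}\psi(-a)\delta_0(a)\,d^\times a=\alpha(c)^{-1}\gamma(0,\delta_0,\psi)^{-1}.$$
By (2.5) and (2.6),
$$\alpha(c)^{-1}\int_E\varphi(Jn(-Z_1),t(c)n(u))\,|c|\,du=\delta_1(z)\Phi_0(-z)\int_E\Phi_1.$$
Both sides are invariant under units. Summing over cosets gives (2.8). ∎

## 3. The local zeta integral at ramified places

Let $S$ be the set of finite places $v\nmid p$ which lie below $\mathfrak n\mathfrak d$ or divide the conductor of $\varepsilon_0$. Fix $v\in S$, of residue characteristic $\ell$. The restrictions of $\omega$ and $\varepsilon$ to units do not depend on $\mathbf x$. Let $W$ and $W'$ be the new vectors of $\Pi$ and $\Pi^\vee$ with value $1$ at $t(\mathbf d^{-1})$.

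**Proposition 3.1.** *There are sections $\varphi$ and $\varphi^\natural$, transforming like $W$ under $K=K_0(\mathfrak n)$, with the following properties.*

*(1) We have $Z(W',\varphi_s)/\langle W,W'\rangle=u_v\prod_{w|v}D_w^{-1}$, where $u_v$ is a power of $\sqrt\ell$ independent of $\mathbf x$ and $s$. For $\det B\ne0$, the value $W_B(t(c),\varphi)$ is a Laurent polynomial in $\varepsilon(\varpi_v)$ and the $\omega(\varpi_w)$. Its coefficients lie in $\mathbf Z[1/\ell,\mu_M]$ and do not depend on $\mathbf x$.*

*(2) The section $\varphi^\natural$ depends on $Q$, is rational in $\varepsilon(\varpi_v)$, and satisfies $Z(W',\varphi_s^\natural)=L_v(V_{\mathbf x},s)Z(W',\varphi_s)$. Its nonsingular Whittaker integrals are entire in $s$. For $\det B\neq 0$, the values $W_B(t(c),\varphi^\natural)$ are Laurent polynomials in $\varepsilon(\varpi_v)$. Their coefficients lie in a bounded subset of a finite extension of $\mathbf Q_p$, independent of $B$ and $c$.*

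*Proof.* (1) Choose $N\ge1$ such that $\varepsilon$ and $\omega$ are trivial on $1+\ell^N\mathcal O_F$. By finite Fourier analysis,
$$\mathbf 1_{1+\ell^N\mathcal O_F}(a)=\sum_ib_i\,\psi(-a\,\mathrm{tr}\,x_i)\qquad(a\in\mathcal O_F)$$
with $x_i\in E$ and $b_i\in\mathbf Z[1/\ell,\mu_{\ell^\infty}]$. Put $g_i=n(x_i)t(\mathbf d^{-1})$. Let $\phi_i$ be supported on $g_iE^\times K$, equal to $1$ at $g_i$, and transform like $W$ under $E^\times K$. Define
$$\varphi(\eta,g)=\sum_ib_i\int_{F^\times}\int_{U^0}\xi(a)^{-1}\phi_i(ut(a)g)\,du\,d^\times a.$$
This function transforms by $\xi$ under $R$ and has compact support modulo $E^\times R$. It therefore determines a section supported in the open orbit. Unfolding gives
$$Z(W',\varphi)=\mathrm{vol}(\overline K)\sum_ib_i\int_{F^\times}\psi(-a\,\mathrm{tr}\,x_i)\,W'(t(a\mathbf d^{-1}))\,\varepsilon\omega(a)\,d^\times a=\mathrm{vol}(\overline K)\,\mathrm{vol}(1+\ell^N\mathcal O_F),$$
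where $\overline K$ is the image of $K$ in $\mathrm{PGL}_2(E)$.

Put $e_w=1$ for $w\mid\mathfrak n$ and $e_w=1+q_w^{-1}$ otherwise. Then $\mathrm{vol}(\overline K_w)$ is $e_w\mathrm{vol}(\mathcal O_w^\times)$ times a power of $\sqrt\ell$. The standard formulas for new vectors give $\langle W_w,W'_w\rangle=e_w\mathrm{vol}(\mathcal O_w^\times)D_w$. This proves the first assertion.

Choose $M$ divisible by $\ell^N$ such that $\mathbf Z[1/\ell,\mu_M]$ contains $\sqrt\ell$, the $b_i$, and the values of $\varepsilon$ and $\omega$ on units. For fixed $g$, the function $\varphi(\cdot,g)$ has a level independent of $\mathbf x$, and its values are Laurent polynomials of the stated kind.

By Karel's lemma [Ka], a nonsingular Whittaker integral of a standard section equals the integral over any sufficiently large lattice, uniformly in $s$. So $W_B(t(c))$ is a Laurent polynomial over $\mathbf Z[1/\ell,\mu_{M\ell^\infty}]$. An automorphism fixing $\mu_M$ replaces $\psi$ by $\psi(a\,\cdot)$ for some $a\in1+\ell^N\mathbf Z_\ell$. This does not change the integral, because $n(Z/a)=t(a)^{-1}n(Z)t(a)$ and $t(a)$ commutes with $t(c)$ and fixes $\varphi$. Hence the coefficients lie in $\mathbf Z[1/\ell,\mu_M]$.

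(2) Fix $Q$ and regard $X=\varepsilon(\varpi_v)$ as a variable. Put $\varepsilon'=\varepsilon^{-1}\omega^{-1}|\cdot|^{-2}$. Let $V$ and $V'=V^\vee(1)$ be the twists of $\mathrm{As}(V_\Pi)$ by $\varepsilon$ and $\varepsilon'$. Let $\varphi'$ be the section of (1) for $\varepsilon'$.

Let $M^*:I(\omega,\varepsilon')\to I(\omega,\varepsilon)$ be the intertwining operator, normalized by gamma factors as in [Ch]. We apply it to the first variable of $\varphi'$. Write $\doteq$ for equality up to a unit of $\mathbf C[X^{\pm1}]$ independent of $B$ and $g$. We use two known identities:
$$Z(W',M^*\varphi')\doteq\frac{L_v(V,0)}{L_v(V',0)}\,Z(W',\varphi'),\qquad W_B(g,M^*\varphi')\doteq\pm\theta(\det B)\,W_B(g,\varphi').$$
The first is the local functional equation [PSR, I1], together with the equality of its gamma factor with that of the Weil–Deligne representation up to a monomial [Ch, Theorem 1.1]. The second is the functional equation of the nonsingular degenerate Whittaker functionals in odd degree [I2].

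By temperedness, $L_v(V,0)^{-1}$ and $L_v(V',0)^{-1}$ are coprime in $\mathbf C[X^{\pm1}]$. Hence $L_v(V,0)$ is a $\mathbf C[X^{\pm1}]$-linear combination of $1$ and $L_v(V,0)/L_v(V',0)$. So there are Laurent polynomials $A$ and $A'$ such that
$$\varphi^\natural=A(X)\varphi+A'(X)M^*\varphi'$$
has the required integral. The remaining assertions follow from (1) and the second identity, since the values of $\omega_v$ are $p$-adic units. ∎

The next lemma is a case of the rigidity of pure specializations; compare [Sa].

**Lemma 3.2.** *There is a polynomial $P_v\in1+X\mathbf I[X]$ such that $P_v([\mathrm{Frob}_v])\in\mathbf I[[\Gamma]]$ takes the value $L_v(V_{\mathbf x},0)^{-1}$ at every $\mathbf x$.*

*Proof.* Form the tensor induction of the representations in Definition 1.1(2), and twist it by $\varepsilon_0$. Let $P_v$ be $\det(1-X\,\mathrm{Frob}_v)$ on its inertia invariants. Frobenius preserves a finitely generated lattice and $\mathbf I$ is normal, so $P_v\in\mathbf I[X]$.

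Fix $Q$ and pass to the strict henselization of $\mathbf I_Q$. The monodromy theorem gives a Weil–Deligne representation on a free module over this ring, with monodromy $\mathcal N$. The invariants of its finite inertia action form a direct summand. Decompose this summand as $\bigoplus M_a$ according to the residual eigenvalues $a$ of Frobenius.

The fibre at $Q$ is pure, by temperedness and local-global compatibility. So each map $\mathcal N:M_a\to M_{a/q_v}$ is residually injective or surjective. It is then split injective or surjective. Therefore $\ker\mathcal N$ is a direct summand whose formation commutes with specialization. ∎

## 4. The local zeta integral at real places

Let $v$ be real, with weights $k_1,k_2,k_3$ above it, and let $\mathbf x$ be balanced. Put
$$l_i=j_v-k_i,\qquad l=l_1+l_2+l_3,\qquad n_i=l-l_i,\qquad\kappa=k_1+k_2+k_3-2j_v.$$
Then $k_i=\kappa+n_i$ and $j_v=\kappa+l$. Because $\mathbf x$ is balanced, we can choose an integer $e$ with
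$$\max(0,2-\kappa)\le e\le\min_il_i.\tag{4.1}$$
Define a polynomial on symmetric matrices by
$$\mathcal P(T)=(4\det T)^e(2T_{23})^{l_1-e}(2T_{13})^{l_2-e}(2T_{12})^{l_3-e}.$$
By (2.1), $\mathcal P(B(0,y))=y_1^{l_1}y_2^{l_2}y_3^{l_3}$.

On $\mathrm{Sp}_6(\mathbf R)$ put $\Lambda=Ci+D$ and $\Theta=\Lambda^{-1}\overline\Lambda$. The entries of the symmetric matrix $\Theta$ are, up to conventions, the functions of Ikeda used in [HY, §4]. Since $\theta(a)=a^{2-\kappa}$, the function
$$f^\kappa_s=(\det\Lambda)^{-\kappa}|\det\Lambda|^{-2(s+2-\kappa)}$$
extends uniquely to a vector of $I(\omega,\varepsilon|\cdot|^s)$.

The complexified Lie algebra contains commuting raising operators $X(T)=\sum T_{ij}X_{ij}$, for symmetric $T$, with $X(T)\Lambda=-\overline\Lambda T$ and $X(T)\overline\Lambda=0$. Hence
$$X(T)f_s^\kappa=(s+2)\,\mathrm{tr}(\Theta T)f_s^\kappa,\qquad X(T)\Theta=\Theta T\Theta,\qquad X(T)(g\cdot i)=2i\,{}^t\Lambda^{-1}T\Lambda^{-1}.\tag{4.2}$$
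Put $C_\kappa=i^\kappa2^{3\kappa-2}\pi^4$. Let $\varphi_s$ be the extension of
$$C_\kappa^{-1}(-4\pi)^{-l}\,\mathcal P(X)f_s^\kappa.$$
It has weight $(k_1,k_2,k_3)$.

**Proposition 4.1.** *Let $\det B\neq0$. Then $W_B(g,\varphi_s)$ is entire in $s$. At $s=0$ it vanishes identically if $B$ is indefinite, and for $Y\gg0$*
$$W_B(t(Y))=\mathbf 1_{B>0}\cdot Y^m\,\mathcal P^\sharp(B,Y^{-1})\,e^{-2\pi\,\mathrm{tr}BY}.$$
*Here $\mathcal P^\sharp$ is a polynomial with $\mathcal P^\sharp(B,0)=\mathcal P(B)$.*

*Proof.* We use two results of Shimura [Sh1, (1.29) and Theorem 4.2] on the integral
$$\int_{\mathcal S}\det(Z+i)^{-a}\det(Z-i)^{-b}e^{-2\pi i\,\mathrm{tr}BZ}\,dZ.$$
First, it is entire in $(a,b)$, and it vanishes for $b\in\mathbf Z_{\le0}$ unless $B>0$. Second, for $B>0$ it equals
$$\frac{i^{3(b-a)}(2\pi)^6e^{-2\pi\,\mathrm{tr}B}}{8\,\Gamma_3(a)\Gamma_3(b)}\int_{u>0}e^{-2\,\mathrm{tr}\,u}\det(u+2\pi B)^{a-2}(\det u)^{b-2}\,du,$$
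where $\Gamma_3(a)=\pi^{3/2}\Gamma(a)\Gamma(a-\frac12)\Gamma(a-1)$.

The vector $\det(X)^ef_s^\kappa$ has scalar $\mathrm U(3)$-type $\kappa+2e$. So it is a polynomial in $s$ times the scalar vector with $b=s+2-\kappa-e$. By (4.1), this gives the vanishing statements.

Let $B>0$ and $s=0$. For $f_0^\kappa$ we have $a=2$ and $b=2-\kappa$, and Shimura's formula gives $C_\kappa e^{-2\pi\,\mathrm{tr}B}$. The Whittaker function of $f_0^\kappa$ on $\mathrm{Sp}_6(\mathbf R)$ is therefore
$$C_\kappa(\det\Lambda)^{-\kappa}e^{2\pi i\,\mathrm{tr}(B\,g\cdot i)}.$$
The operator $\exp X(T)$ replaces $\Lambda$ by $\Lambda(1-\Theta T)$. By (4.2), it adds $2i\,{}^t\Lambda^{-1}T(1-\Theta T)^{-1}\Lambda^{-1}$ to $g\cdot i$. Evaluating at $\mathrm{diag}(Y^{1/2},Y^{-1/2})$ gives the stated formula, with
$$\mathcal P^\sharp(B,Y^{-1})=(-4\pi)^{-l}\,\mathcal P(\partial_T)\Bigl[\det(1-Y^{-1}T)^{-\kappa}\,e^{-4\pi\,\mathrm{tr}(BT(1-Y^{-1}T)^{-1})}\Bigr]_{T=0}.\tag{4.3}$$
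Here $\partial_T$ is normalized by $\partial_Te^{\mathrm{tr}BT}=Be^{\mathrm{tr}BT}$. ∎

Let $W$ and $W'$ be the Whittaker functions of weights $k$ and $-k$ with values $Y^me^{-2\pi\sum Y_i}$ and $Y^{k-m}e^{-2\pi\sum Y_i}$ at $t(Y)$ for $Y\gg0$.

**Proposition 4.2.** *At $s=0$,*
$$\frac{Z(W',\varphi_s)}{\langle W,W'\rangle}=\frac{4\,(-1)^{k_1+k_2+k_3}\,\Gamma_v}{\prod_i\pi^{-1}\Gamma_{\mathbf C}(k_i)}.$$

*Proof.* Let $\mathrm{Re}\,s\gg0$ and put $A=s+1$. The operators $X_{ii}$ lie in the complexified Lie algebra of $G$ and kill $W'$. So the zeta integral kills their images. Write $\equiv$ for congruence modulo these images. All the $X_{ij}$ preserve this relation.

For $b\in\mathbf Z_{\ge0}^3$ put $\langle b\rangle=\Theta_{23}^{b_1}\Theta_{13}^{b_2}\Theta_{12}^{b_3}f_s^\kappa$ and $|b|=b_1+b_2+b_3$. Applying $X_{33}$ and $X_{22}$ to $\langle b\rangle$ and using (4.2), we get
$$\Theta_{33}\langle b\rangle\equiv\frac{-b_3\langle b+(1,1,-1)\rangle}{A+1+b_1+b_2},\qquad\Theta_{22}\langle b\rangle\equiv\frac{-b_2\langle b+(1,-1,1)\rangle}{A+1+b_1+b_3}.$$
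Put $b^+=b+(1,0,0)$, $d_2=A+b_1+b_3$ and $d_3=A+b_1+b_2$. For $b_1\geq1$, applying $X_{33}$ to $\Theta_{22}\langle b-(1,0,0)\rangle$ gives
$$\Theta_{22}\Theta_{33}\langle b-(1,0,0)\rangle\equiv\frac{b_3(b_2+1)-d_2}{d_2d_3}\langle b^+\rangle.$$
Again by (4.2),
$$\begin{aligned}2X_{23}\langle b\rangle={}&(2A+2+|b|)\langle b^+\rangle+b_1\Theta_{22}\Theta_{33}\langle b-(1,0,0)\rangle\\&+b_2\Theta_{33}\langle b+(0,-1,1)\rangle+b_3\Theta_{22}\langle b+(0,1,-1)\rangle.\end{aligned}$$
So $d_2d_3\cdot2X_{23}\langle b\rangle$ is congruent to $\langle b^+\rangle$ times
$$\begin{aligned}&(2A+2+|b|)d_2d_3+b_1b_3(b_2+1)-b_1d_2-b_2(b_3+1)d_2-b_3(b_2+1)d_3\\&\qquad=(A+1+|b|)(2A+|b|)(A+b_1).\end{aligned}$$
Write $(a)_n=\Gamma(a+n)/\Gamma(a)$. By symmetry and induction,
$$\mathcal P(X)f_s^\kappa\equiv2^lX_{23}^{l_1}X_{13}^{l_2}X_{12}^{l_3}f_s^\kappa\equiv(s+2)_l\,(2s+2)_l\prod_i\frac{(s+1)_{l_i}}{(s+1)_{n_i}}\cdot\langle l_1,l_2,l_3\rangle.\tag{4.4}$$

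It remains to integrate $\langle l_1,l_2,l_3\rangle$. Consider the point $\eta\,n(u)\,\mathrm{diag}(y^{1/2},y^{-1/2})$, and put $x=\mathrm{tr}\,u$, $y_0=\mathrm{tr}\,y$ and $z=x+iy_0$. By (2.2) and its logarithmic derivative,
$$\det\Lambda=z/\sqrt{y_1y_2y_3},\qquad\Theta_{jk}=-2i\sqrt{y_jy_k}/z\quad(j\neq k).$$
Our measure on $\mathrm{PSL}_2(\mathbf R)$ is $du\,dy/y^2$ times the measure of volume $\pi$ on $\mathrm{PSO}(2)$. So the zeta integral of $\langle l_1,l_2,l_3\rangle$ is
$$\pi^3(-2i)^l\int_{\mathbf R_+^3}\int_{\mathbf R}\prod_iy_i^{s+1+n_i}\,e^{-2\pi y_0-2\pi ix}\,z^{-\kappa-l}|z|^{-2(s+2-\kappa)}\,dx\,d^\times y.$$
With $a=s+2+l$ and $a'=s+2-\kappa$, we have
$$\int_{\mathbf R}z^{-a}\bar z^{-a'}e^{-2\pi ix}dx=\frac{i^{a'-a}(2\pi)^{a+a'}}{\Gamma(a)\Gamma(a')}\int_0^\infty(1+t)^{a-1}t^{a'-1}e^{-2\pi y_0(1+2t)}dt.$$
The integrals over the $y_i$ are now gamma integrals, and the one over $t$ is a beta integral. The result is
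$$\pi^3(-2)^l\,i^{-\kappa}\,\frac{(2\pi)^{2s+4-\kappa+l}}{(4\pi)^{3s+3+2l}}\cdot\frac{\Gamma(s+j_v)\prod_i\Gamma(s+1+n_i)}{\Gamma(s+2+l)\,\Gamma(2s+2+l)}.$$
Multiply by the constant in (4.4) and by $C_\kappa^{-1}(-4\pi)^{-l}$, and set $s=0$. Since $\sum k_i=3\kappa+2l$, we obtain
$$Z(W',\varphi_0)=(-1)^\kappa\,2^{-1-\sum k_i}\,\pi^3\,\Gamma_v.$$
Finally, $\langle W,W'\rangle=\prod_i2^{-k_i-1}\Gamma_{\mathbf C}(k_i)$. ∎

## 5. The family of pull-backs of Eisenstein series

### 5.1. The Fourier expansion

Let $\mathbf x$ be balanced, and put $S^+=S\cup\{v\mid p\infty\}$. Let $\varphi_s$ be the product of the local sections above, taking the sections $\varphi$ of Proposition 3.1 at $S$. Define
$$\mathcal G_s(g)=2^{1-r}\prod_{v\notin S^+}\Delta_v(s)\sum_{a\in E^\times/F^\times E^{\times2}}\ \sum_{\tilde\gamma\in P(F)\backslash\mathrm{GSp}_6(F)}\varphi_s(\tilde\gamma,t(a)g).$$
The inner sum is a pull-back of a Siegel Eisenstein series. The elements $t(a)$ represent $E^\times G(F)\backslash\mathrm{GL}_2(E)$. For given $g$, only classes $a$ unramified outside a fixed finite set contribute, and there are finitely many of these. So $\mathcal G_s$ is a function of moderate growth on $\mathrm{GL}_2(E)\backslash\mathrm{GL}_2(\mathbf A_E)$.

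Define $\mathcal G_s^\natural$ in the same way, using the sections $\varphi^\natural$. The next two statements apply to both series.

**Proposition 5.1.** *The series $\mathcal G_s$ is entire, and $\mathcal G_{\mathbf x}:=\mathcal G_0$ is nearly holomorphic. Its constant terms along the factors $E_i$ vanish at all $g$ with $g_p$ upper triangular. The coefficient $\mathbf a(c,\mathcal G_{\mathbf x})$ vanishes unless $c_p\in p\mathcal O_{E,p}$, and in that case*
$$\mathbf a(c,\mathcal G_{\mathbf x})=\sum_{(a,y)}(ac_p)^m\alpha(ac_p)\cdot\delta_1(y)\,\mathcal P^\sharp\bigl(B,(aY)^{-1}\bigr)\cdot w(B,ac),\qquad B=B(a^{-1},y).\tag{5.1}$$
*Here $(a,y)$ runs over a finite subset of $E^\times\times E^\times$ independent of $\mathbf x$, with $a\gg0$ and with $ac_p$ and $y$ units at $p$. The polynomial $\mathcal P^\sharp$ is the product over the real places, and*
$$w(B,c)=\prod_{v\in S}W_B(t(c_v))\prod_{v\notin S^+}\Delta_v(0)W_B(t(c_v)).$$

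*Proof.* Let $g_p$ be upper triangular. Consider the normalized Siegel Eisenstein series of $\varphi_s(\cdot,g)$ at points whose $p$-component lies in $P$. The section at $p$ is supported in the big cell, so the $B$-th Fourier coefficient is the product of the local Whittaker integrals. It vanishes for singular $B$ by (2.7), and it is entire for nonsingular $B$. The leading coefficient at a pole would thus vanish at all these points, hence everywhere by weak approximation. So there is no pole.

At $s=0$ only matrices $B(x,y)$ which are definite at every real place occur, by Proposition 4.1. For these $x\in E^\times$. This gives the assertion on constant terms.

The term indexed by $a$ and $B(x,y)$ transforms under $n(u)$ by $\psi_E(axu)$. So the Whittaker function collects the terms with $x=a^{-1}$. By the support of the sections at $p\infty$ and weak approximation, each contributing class has a representative $a\gg0$ with $ac_p$ a unit. The element $y$ lies in a fixed lattice and is bounded by the positivity of $B$.

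The group $\{\zeta\in\mu_2(E):\mathrm N\zeta=1\}$ has order $2^{r-1}$ and acts freely on the $y$. Replacing $y$ by $\zeta y$ multiplies the local integral at $v$ by $\omega_v(\zeta)$, and so does not change the product. We cancel $2^{1-r}$ by summing over orbit representatives. Now (2.7) and Proposition 4.1 give (5.1).

By strong approximation, these expansions determine the form. They are polynomials of bounded degree in $Y^{-1}$, so the form is nearly holomorphic. ∎

### 5.2. The ordinary projection

Let $\boldsymbol\varepsilon$ be $\varepsilon_0$ times the tautological character $\mathbf A_F^\times\to\Gamma\subset\mathbf I[[\Gamma]]^\times$. On $\mathcal O_{E,p}^\times$ define
$$\boldsymbol\vartheta=\boldsymbol\omega\boldsymbol\alpha^{-2}\cdot(\boldsymbol\alpha\boldsymbol\varepsilon)\circ\mathrm N.$$
The value of $\boldsymbol\vartheta(y)$ at $\mathbf x$ is
$$\delta_1(y)\prod_{v|\infty}\prod_{\tau|v}y_\tau^{j_v-k_\tau}=\delta_1(y)\,\mathcal P^\sharp(B(0,y),0).$$

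By §2.2 and Proposition 3.1, $w(B,c)$ is the value at $\mathbf x$ of an element $\mathbf w(B,c)$ of a compact module $\mathcal M$. For $\mathcal G$ we take $\mathcal M=\mathbf I[[\Gamma]]$. For $\mathcal G^\natural$ the point $Q$ is fixed, and we take $\mathcal M=p^{-N'}\mathcal O'[[\Gamma]]$, for a suitable integer $N'$ and finite extension $\mathcal O'$ of $\mathcal O$. Put
$$\mathbf A(c)=\sum_{(a,y)}\boldsymbol\alpha(ac_p)\,\boldsymbol\vartheta(y)\,\mathbf w(B,ac)\in\mathcal M.$$

**Proposition 5.2.** *The limit $e_{\rm ord}\mathcal G_{\mathbf x}=\lim_nU(p)^{n!}\mathcal G_{\mathbf x}$ exists and lies in $S_Q$. For each $c$, some element of $\mathcal M$ takes the value $\mathbf a(c,e_{\rm ord}\mathcal G_{\mathbf x})$ at every balanced $\mathbf x$.*

*Proof.* Fix $\mathbf x$. The forms $U(c')\mathcal G_{\mathbf x}$ lie in a finite-dimensional space of nearly holomorphic forms. By (5.1) they form a $p$-adically bounded set. So the eigenvalues of the operators $U(c')$ on their span are integral. Hence the limit $g=e_{\rm ord}\mathcal G_{\mathbf x}$ exists, and it lies in the unit-eigenvalue part of $U(\varpi_w)$ for every $w\mid p$.

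In (5.1) we have $a^{-1}\in c_p\mathcal O_{E,p}^\times$. Therefore, coefficientwise in $Y^{-1}$,
$$\mathbf a(p^nc,\mathcal G_{\mathbf x})-\mathbf A(p^nc)(\mathbf x)\longrightarrow0\qquad(n\to\infty).$$
So $g$ is holomorphic, and $\mathbf a(c,g)=\lim\mathbf A(p^{n!}c)(\mathbf x)$ for $c_p\in\mathfrak d^{-1}$. Any accumulation point of the sequence $\mathbf A(p^{n!}c)$ in $\mathcal M$ has the required values. For other $c$ the coefficient is zero.

It remains to prove that $g$ is cuspidal; compare [HY, §6.4]. Its constant term along $E_i$ vanishes when the $p$-component is upper triangular. By weak approximation on the other factors, this condition is needed only at places of $E_i$. In the $E_i$-variable, the constant term lies in a finite sum of unnormalized inductions of pairs of Hecke characters $(\chi_1,\chi_2)$, with infinity types $m$ and $m-k$.

At a place $w\mid p$ of $E_i$, the vectors of such an induction which vanish at $1$ are the Schwartz functions of $u$ on the cell $Jn(u)$. On those fixed by $n(\mathcal O_w)$, the operator $U(\varpi_w)$ shrinks supports to $\mathcal O_w$. Its only nonzero eigenvalue there is $\varpi_w^m\chi_2(\varpi_w)|\varpi_w|$. This has the valuation of $\varpi_w^{k-1}$, so it is not a unit. Hence evaluation at $1$ is injective on the unit-eigenvalue part. Applying this at each such $w$ shows that the constant term is zero. ∎

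## 6. The $p$-adic twisted triple product $L$-function

### 6.1. The global integral

Let $f'_L\in\Pi^\vee$ be the cusp form whose Whittaker function is the product of the vectors $W'$ of §§2–4, with $W'_L$ at $p$. For an automorphic form $g$ with central character $\omega$, put
$$\lambda_\Pi(g)=\lim_L\int_{\mathrm{PGL}_2(E)\backslash\mathrm{PGL}_2(\mathbf A_E)}g\,f'_L.$$
This depends only on the projection of $g$ to $\Pi$. By Lemma 2.1 the limit stabilizes, and
$$\lambda_\Pi(U(p)g)=p^m\alpha(p)\,\lambda_\Pi(g).\tag{6.1}$$

**Proposition 6.1.** *Put $u_S=\prod_{v\in S}u_v\in\mathcal O^\times$. Then*
$$\frac{\lambda_\Pi(\mathcal G^\natural_{\mathbf x})}{\lambda_\Pi(f_\Pi)}=u_S\,L^*(\mathbf x),\qquad\frac{\lambda_\Pi(\mathcal G_{\mathbf x})}{\lambda_\Pi(f_\Pi)}=u_S\,L^*(\mathbf x)\prod_{v\in S}L_v(V_{\mathbf x},0)^{-1}.$$

*Proof.* Let $\mathrm{Re}\,s\gg0$. The non-open orbits contribute nothing, by cuspidality [PSR]. The map $G(F)/F^\times\to\mathrm{PGL}_2(E)$ has kernel of order $2^{r-1}$, which cancels the factor $2^{1-r}$. So the open orbit gives the integral of $\varphi_s(\eta,g)f'_L(g)$ over $R(F)\backslash\mathrm{PGL}_2(\mathbf A_E)$, times the normalizing factor.

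The integral of $f'_L$ over $U^0(F)\backslash U^0(\mathbf A_F)$ is $\sum_{a\in F^\times}W'(t(a)g)$. With (2.3) we obtain
$$\lambda_\Pi(\mathcal G_s)=\frac{L^{S^+}(V_{\mathbf x},s)}{\zeta_E^{S^+}(2)}\prod_{v\in S^+}Z(W'_v,\varphi_{v,s}).$$
This identity continues to $s=0$, and likewise for $\mathcal G_s^\natural$.

The Rankin–Selberg formula for the Petersson pairing [Wa, Proposition 6], applied to each $E_i$ and written for our measures, is
$$\lambda_\Pi(f_\Pi)=2^r\,\frac{L^{S^+}(1,\Pi,\mathrm{Ad})}{\zeta_E^{S^+}(2)}\prod_{v\in S^+}\langle W_v,W'_v\rangle.$$
This is nonzero because $\alpha_w\neq\beta_w$ for all $w\mid p$. Divide the two formulas, and insert Lemma 2.1 and Propositions 2.2, 3.1 and 4.2. The signs agree because
$$(-1)^{\sum k_\tau}=i^{\sum(k_\tau-1)}\big/(-i)^{\sum(k_\tau+1)}.\qquad∎$$

### 6.2. Proof of Theorem A

By (6.1), $\lambda_\Pi\circ e_{\rm ord}=\lambda_\Pi$. On $S_Q$ we have $\lambda_\Pi=\lambda_\Pi(f_Q)\,\mathrm{pr}_Q$. So Proposition 6.1 computes $\mathrm{pr}_Q$ on both ordinary projections.

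Let $H\in C(\boldsymbol\Pi)$, and let $T_H$ be a corresponding polynomial in the Hecke operators. The standard formulas for their action on Fourier coefficients give finitely many $h_i\in\mathbf I$ and ideles $c_i$, independent of $Q$, such that
$$H(Q)\,\mathrm{pr}_Q(g)=\mathbf a(\mathbf d^{-1},T_Hg)=\sum_ih_i(Q)\,\mathbf a(c_i,g)\qquad(g\in S_Q).$$
Put $P_S=\prod_{v\in S}P_v([\mathrm{Frob}_v])$. Propositions 5.2 and 6.1 for $\mathcal G$ give an element $\mathcal L^S\in\mathbf I[[\Gamma]]$ with
$$\mathcal L^S(\mathbf x)=P_S(\mathbf x)\,H(Q)\,L^*(\mathbf x)\qquad\text{for all balanced }\mathbf x.$$

Now fix a point $Q$ occurring in a balanced point. Since $S_Q$ is finite-dimensional, $\mathrm{pr}_Q$ is a finite linear combination of Fourier coefficients. Enlarge $\mathcal O'$ if necessary. The same propositions for $\mathcal G^\natural$ give $\mathcal L_Q^\natural\in\mathcal O'[[\Gamma]][1/p]$ with
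$$\mathcal L_Q^\natural(\mathbf x)=L^*(\mathbf x)\qquad\text{for all balanced }\mathbf x\text{ above }Q.$$
There are infinitely many such $\mathbf x$. Hence
$$\mathcal L^S(Q)=P_S(Q)\cdot H(Q)\,\mathcal L_Q^\natural\qquad\text{in }\mathcal O'[[\Gamma]][1/p].\tag{6.2}$$

Identify $\mathbf I[[\Gamma]]$ with $\mathbf I[[T]]$. Each $\mathrm{Frob}_v$ has infinite order in $\Gamma$, and $P_v(0)=1$. So $P_S$ is nonzero modulo the maximal ideal of $\mathbf I$. Let $n$ be the order of vanishing of this reduction at $T=0$. Weierstrass division gives
$$\mathcal L^S=P_S\,\mathcal L_H+\mathcal R,\qquad\mathcal L_H\in\mathbf I[[T]],\quad\mathcal R\in\mathbf I[T],\quad\deg\mathcal R<n.$$
Specialize at $Q$. The series $P_S(Q)$ still has Weierstrass degree $n$, and division by it is unique in $\mathcal O'[[T]][1/p]$. Comparison with (6.2) gives $\mathcal R(Q)=0$ and
$$\mathcal L_H(Q)=H(Q)\,\mathcal L_Q^\natural.$$
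This is the interpolation formula at every balanced point above $Q$, including those where $P_S$ vanishes. Uniqueness follows from Zariski density. ∎

## 7. Forms of positive slope

We prove Theorem B by the method of admissible distributions, which was used for three elliptic modular forms in [BP]. Propositions 5.1 and 6.1 did not use ordinarity, and we apply them to $\mathcal G^\natural$. Below, $C$ denotes various constants independent of $n$, $j$ and $\chi$.

Let $j_0\le j\le j_1$ be the balanced integers. The reflection $j_v\mapsto\sum_{\tau|v}k_\tau-2-j_v$ acts on $j$ in the same way for all $v$, and it preserves this interval. So $e=j-j_0$ satisfies (4.1) at every real place. With this choice, $\mathcal P/(4\det)^e$ does not depend on $j$.

Let $n$ be large, and let $\chi$ be trivial on $\Gamma_n=1+p^n\mathbf Z_p$.

**The level.** The function $\Phi$ of §2.4 is supported in $p^{-n}$ times a fixed lattice, and it is invariant under another fixed lattice. The lower row of $Jn(Z)n^-(u)$ is $(1+Zu)\cdot(1,(1+Zu)^{-1}Z)$. Let $Z$ lie in the support of $\Phi$, and let $u\in p^{2n+C}\mathcal O_{E,p}$. Then $\theta(\det(1+Zu))=1$, and $(1+Zu)^{-1}Z-Z$ lies in the second lattice. So $n^-(u)$ fixes the section, as in [HY, §2.3].

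Since $U(p)$ lowers the level, $U(p)^{2n}\mathcal G^\natural_{\mathbf x}$ lies in a finite-dimensional space independent of $n$ and $\mathbf x$. On that space, $\lambda_\Pi$ is a finite linear combination of coefficients of monomials $Y^{-\mathbf r}$ in the polynomials $\mathbf a(c,\cdot)$.

**The dependence on $j$.** In the bracket of (4.3), the coefficient of $Y^{-\mathbf r}$ is $e^{-4\pi\,\mathrm{tr}BT}$ times a polynomial of total degree at most $2|\mathbf r|$ in $(T,\kappa)$. Each factor $T$ turns into one derivative of $\mathcal P$. So the coefficient of $Y^{-\mathbf r}$ in $\mathcal P^\sharp(B,Y^{-1})/(4\det B)^e$ is a polynomial in $j$ of degree at most $2|\mathbf r|$. Its coefficients are fixed polynomials in $B$ and $(\det B)^{-1}$.

Apply (5.1) to $p^{2n}c$. The monomial $Y^{-\mathbf r}$ carries the factor $a^{-\mathbf r}$, which has valuation at least $2n|\mathbf r|-C$. By (2.1), the number $\zeta=\mathrm N_{F/\mathbf Q}(4\det B/\mathrm Ny)$ lies in $\Gamma_n$. So $\zeta^e$ is the value at $\mathbf x$ of $\zeta^{-j_0}[\zeta]$. Together with (6.1) and Proposition 6.1, this gives
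$$L^*(\mathbf x)=(p^m\alpha(p))^{-2n}\sum_{0\le i\le C}p^{ni}\,j^i\int_\Gamma\gamma^j\chi(\gamma)\,d\mu_{n,i}(\gamma).\tag{7.1}$$
Here the measures $\mu_{n,i}$ do not depend on $j$ or $\chi$, and they are bounded uniformly in $n$.

**Admissibility.** Define a linear form $\mathcal D$ on locally polynomial functions of degree at most $j_1-j_0$ by $\mathcal D(\gamma^{j-j_0}\chi)=L^*(\mathbf x)$. Let $\gamma_0\in\Gamma$ and $0\le d\le j_1-j_0$. By (7.1),
$$\mathcal D\bigl((\gamma-\gamma_0)^d\,\mathbf 1_{\gamma_0\Gamma_n}\bigr)=(p^m\alpha(p))^{-2n}\sum_ip^{ni}\int_{\gamma_0\Gamma_n}\Bigl(\gamma\frac{\partial}{\partial\gamma}\Bigr)^i\bigl(\gamma^{j_0}(\gamma-\gamma_0)^d\bigr)\,d\mu_{n,i}.$$
The right side has valuation at least $n(d-2h)-C$. Since $2h<j_1-j_0+1$, the theorem of Amice–Vélu and Višik [AV] extends $\mathcal D$ uniquely to a distribution of order $2h$. Its product with $\gamma^{-j_0}$ is the distribution of Theorem B. ∎
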